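\documentclass{article}

\usepackage{microtype}
\usepackage[nottoc]{tocbibind}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,dsfont}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\kk}{\mathds{k}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\ZZ}{\mathscr{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fM}{\mathfrak{M}}
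\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Fun}{\mathbf{Fun}}
\newcommand{\EEnd}{\mathbf{End}}
\newcommand{\nV}[1]{\mathbf{#1Vect}}

\title{On the Dualizability of Fusion $n$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, over a field of characteristic zero and for every $n$, all multifusion $n$-categories are separable, and are therefore fully dualizable objects of a Morita $(n+2)$-category. Here multifusion means rigid and compact semisimple, with no condition on the Drinfeld center. The result was known for $n\leq 2$. Conversely, a Cauchy complete linear monoidal $n$-category that is Morita 2-dualizable is multifusion. Over an arbitrary field and for $n\geq 2$, we attach a positive integer to every locally separable fusion $n$-category, and show that separability holds exactly when this integer is non-zero in the field.
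\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In characteristic zero, the Drinfeld center of a fusion 1-category is semisimple \cite{ENO}. This property, called separability, is what makes fusion 1-categories fully dualizable \cite{DSPS}. The corresponding question for the fusion 2-categories of \cite{DR} was settled by D\'ecoppet. He constructed their Morita 4-category in \cite{D10}, proved that its separable objects are fully dualizable, and showed that separability is automatic in characteristic zero. This last step rests on the determination of the Morita equivalence classes of fusion 2-categories in \cite{D9}, later extended to all fields of characteristic zero in \cite{DS}. Related dualizability theorems for braided tensor 1-categories appear in \cite{BJS,D12}. General criteria for dualizability in higher Morita categories are given in \cite{SSS,BV}. They reduce the problem to the dualizability of certain modules, which then has to be established.

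The definition of \cite{DR} has an evident analogue for every $n$, in which one asks only for semisimplicity, finiteness, and the existence of duals and adjoints. For $n\geq 3$, it was to our knowledge not known whether such fusion $n$-categories are separable. In \cite{JF} and \cite{KZ}, dualizability is instead made part of the definition, and \cite{JF} points out that what is being defined is really a \textit{separable} multifusion $n$-category. These works also rely on the theory of higher condensations of \cite{GJF}, parts of which are conditional on assumptions about colimits in higher categories. We prove that the two definitions agree in characteristic zero, and we determine exactly when they differ over other fields. Our proofs use neither a classification nor the conditional results of \cite{GJF}.

\subsection*{Results}

Fix a field $\kk$. By a linear $n$-category we mean a Cauchy complete category enriched in linear $(n-1)$-categories, starting from $\kk$-vector spaces. For $n\geq 2$, it is compact semisimple if its $Hom$'s are compact semisimple, its 1-morphisms have adjoints, and it has finitely many connected components. A multifusion $n$-category is a compact semisimple monoidal $n$-category whose objects have duals. The case $n=2$ of the first two assertions below is due to \cite{D10}.

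\begin{maintheorem}[Thm.\ \ref{thm:charzero} and \ref{thm:Morita}]\label{main:A}
Let $\kk$ have characteristic zero, and let $n\geq 1$.
\begin{enumerate}
\item Compact semisimple bimodules over multifusion $n$-categories are closed under the relative tensor product.
\item Every multifusion $n$-category is separable, and the Morita $(n+2)$-category of multifusion $n$-categories and compact semisimple bimodules is fully dualizable.
\item Every Morita 2-dualizable monoidal linear $n$-category is multifusion.
\end{enumerate}
\end{maintheorem}

\noindent In particular, the Drinfeld center of a multifusion $n$-category is compact semisimple. The theorem is a consequence of the following description of all the dualizable linear $n$-categories.

\begin{maintheorem}[Cor.\ \ref{cor:classification}]\label{main:B}
In characteristic zero, a linear $n$-category is compact semisimple if and only if it is dualizable, if and only if it is fully dualizable.
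\end{maintheorem}

Both theorems fail in every positive characteristic, and the failure is measured by one integer. A multifusion $n$-category is \textit{locally separable} when its underlying $n$-category is dualizable, which is a condition on fusion $(n-1)$-categories. It is \textit{fusion} when its monoidal unit is simple.

\begin{maintheorem}[Thm.\ \ref{thm:degree}]\label{main:C}
Let $\kk$ be any field, and let $n\geq 2$. To each locally separable fusion $n$-category $\fC$ is associated a positive integer $\deg(\fC)$, and $\fC$ is separable if and only if $\deg(\fC)\neq 0$ in $\kk$.
\end{maintheorem}

\noindent The degree is computed without reference to the center. The regular action $\fC\rightarrow \EEnd(\fC)$ induces a tensor functor between the 1-categories obtained by looping $n-1$ times. Over an algebraically closed field, $\deg(\fC)$ is the Frobenius--Perron dimension of the image $S$ of the unit under its right adjoint.

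The proof runs as follows. We show that $\fC$ is separable exactly when the unit of a certain commutative algebra $R$ in $\Omega^{n-1}\ZZ(\fC)$ splits. A base change formula identifies the image of $R$ in $\Omega^{n-1}\fC$ with $S$. The algebra $S$ only involves the underlying $n$-category of $\fC$ and its regular action, and local separability forces $S$ to be separable. Now, for $n\geq 2$, the 1-category $\Omega^{n-1}\ZZ(\fC)$ is \textit{symmetric} monoidal. Thus $S$ behaves like a finite \'etale cover. Its dimension is its number of sheets, and the trace splits the unit of $R$ whenever this number is invertible. For $n=2$ this gives a new proof of the separability theorem of \cite{D9,D10}, whose only deep input is the case $n=1$.

Several ingredients are due to others. Condensates were introduced in \cite{GJF}. The statements of subsections \ref{sub:condensates} and \ref{sub:adjoints}, including the passage from dualizability to full dualizability, are essentially found in \cite[section 4]{GJF} and \cite{JF}, subject to the assumptions mentioned above. We give unconditional proofs of what we need, using the enriched $\infty$-category theory now available. The agreement of the Cauchy and condensation completions for 2-categories is proved in \cite{Kam}. The higher Schur lemma comes from \cite{DR,JF}, and the degree of a commutative separable algebra from \cite{Bal}. For $n=2$, separability was detected by a 1-category of bimodule endomorphisms, and by a scalar dimension, in \cite{D7,D9}.

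\section{Preliminaries}

\subsection{Cauchy Complete $n$-Categories}

Enriched categories are understood in the sense of \cite{GH}, and are univalent. Let $\W$ be a presentably symmetric monoidal $\infty$-category. A $\W$-module is a module in presentable $\infty$-categories, and module functors preserve colimits. An object $M$ of a $\W$-module is \textit{atomic} if the $\W$-valued functor $Hom(M,-)$ preserves colimits and the action of $\W$. We use the following results, see \cite{GH,Hin,Hei1,Hei2,RZ}.

\begin{enumerate}
\item[(E1)] Small $\W$-categories form a presentably symmetric monoidal $\infty$-category, with internal $Hom$ given by the enriched functor category $\Fun$. Every $\W$-module is a large $\W$-category, and enriched functors between modules are the lax linear ones.
\item[(E2)] The Yoneda embedding $\fX\rightarrow\PP(\fX)=\Fun(\fX^{op},\W)$ is fully faithful, and identifies module functors $\PP(\fX)\rightarrow\mathcal{M}$ with enriched functors $\fX\rightarrow\mathcal{M}$. The functor $\PP$ is symmetric monoidal. The module $\PP(\fX)$ has dual $\PP(\fX^{op})$, with evaluation induced by $Hom$ and coevaluation given by the diagonal bimodule.
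\item[(E3)] Representable presheaves are atomic. A module generated under colimits and the action of $\W$ by a set of atomic objects is the module of presheaves on the full subcategory that they span.
\end{enumerate}

We write $Cau(\fX)$ for the full subcategory of atomic objects of $\PP(\fX)$, and say that $\fX$ is \textit{Cauchy complete} if $\fX\rightarrow Cau(\fX)$ is an equivalence. The next lemma is known (compare \cite[section 5]{Hei2}), and we recall a proof.

\begin{Lemma}
The functor $Cau$ is an accessible symmetric monoidal localization. In particular, Cauchy complete $\W$-categories form a presentably symmetric monoidal $\infty$-category, whose limits and internal $Hom$'s are those of $\W$-categories.
\end{Lemma}
\begin{proof}
Choose a regular cardinal $\kappa$ such that $\W$ is $\kappa$-compactly generated and its $\kappa$-compact objects are closed under finite tensor products. Atomic objects are $\kappa$-compact, so $Cau(\fX)$ is small. By (E3), the functor $\fX\rightarrow Cau(\fX)$ is inverted by $\PP$. If $\fY$ is Cauchy complete, functors $\fX\rightarrow\fY$ are the module functors $\PP(\fX)\rightarrow\PP(\fY)$ sending representables to atomic objects. These are the module functors whose right adjoint is a module functor, a condition that only involves $\PP(\fX)$. So $Cau$ is the localization at the functors inverted by $\PP$, and it is symmetric monoidal because $\PP$ is. Finally, view $\PP$ as a functor to the presentable $\infty$-category of $\kappa$-compactly generated modules and module functors preserving $\kappa$-compact objects. It has the right adjoint $\mathcal{M}\mapsto\mathcal{M}^{\kappa}$, so accessibility follows from proposition 5.5.4.16 of \cite{HTT}.
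\end{proof}

\begin{Definition}
Let $\V_0$ be the ordinary category of all $\kk$-vector spaces, and let $\V_{n+1}$ be the $\infty$-category of Cauchy complete $\V_n$-categories. A \textit{linear $n$-category} is an object of $\V_n$, and a \textit{monoidal $n$-category} is an algebra in $\V_n$.
\end{Definition}

We write $\boxtimes$ for the tensor product of $\V_n$, and $\nV{n}$ for its unit. The atomic objects of the module $\V_n$ are the dualizable ones. So $\nV{(n+1)}$ is the full subcategory of dualizable objects of $\V_n$, viewed as enriched over itself. If $\W$ is semiadditive, then atomic objects are closed under finite direct sums, and the atomic objects of $\PP(\fX\sqcup\fY)=\PP(\fX)\times\PP(\fY)$ are the pairs of atomic objects. By induction, every $\V_n$ is semiadditive, and linear $n$-categories have finite direct sums $\boxplus$. A $\V_n$-category has an underlying $(n+1)$-category, and adjoints are taken in the relevant homotopy 2-category.

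Given a set $\mathcal{S}$ of objects of a linear $n$-category, $\langle\mathcal{S}\rangle$ denotes the smallest Cauchy complete full subcategory containing $\mathcal{S}$. It is the Cauchy completion of the full subcategory on $\mathcal{S}$. We say that $X$ \textit{generates} $\fX$ if $\langle X\rangle=\fX$.

Let $\fC$ be a monoidal $n$-category with product $\Box$, often omitted, and unit $I$. We write $\Sigma\fC$ for the Cauchy completion of its one-object delooping. Then $\PP(\Sigma\fC)$ consists of the right $\fC$-modules in $\V_n$, and $\langle X\rangle\simeq\Sigma End(X)$ for any object $X$ of a linear $(n+1)$-category. The functor $\Sigma$ is symmetric monoidal. We also set $\Omega\fC=End_{\fC}(I)$, so that $\Omega$ takes $E_m$-algebras in $\V_n$ to $E_{m+1}$-algebras in $\V_{n-1}$. Left and right adjoints of objects of $\fC$ mean adjoints in the delooping, and $\fC$ is \textit{rigid} if every object has both.

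\begin{Lemma}\label{lem:dualizable}
Let $n\geq 0$, and let $\fX$ be a linear $(n+1)$-category.
\begin{enumerate}
\item $\fX$ is dualizable in $\V_{n+1}$ if and only if its $Hom$'s are dualizable in $\V_n$ and its diagonal bimodule is atomic. In particular, $\Sigma\fC$ is dualizable if and only if $\fC$ is dualizable in $\V_n$ and atomic as a $\fC$-$\fC$-bimodule.
\item If $\fX$ is dualizable, then so is $\fX^{op}$, and a presheaf on $\fX$ is representable if and only if its values are dualizable.
\item Every functor between dualizable linear $(n+1)$-categories has a left and a right adjoint.
\end{enumerate}
\end{Lemma}
\begin{proof}
The functor $\PP$ identifies $\V_{n+1}$ with the subcategory of atomically generated $\V_n$-modules and module functors preserving atomic objects. Duality data are unique, so $\fX$ is dualizable exactly when the evaluation and coevaluation of (E2) preserve atomic objects. This can be tested on generators, which gives 1. In that case the dual of $\fX$ is $\fX^{op}$, paired by $Hom$. Hence the Yoneda embedding $\fX\rightarrow\Fun(\fX^{op},\nV{(n+1)})$ is an equivalence, which gives 2. For $F$ as in 3, the presheaves $Hom(F-,Y)$ are representable by 2, so $F$ has a right adjoint. Passing to opposites gives a left adjoint.
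\end{proof}

\subsection{Condensates}\label{sub:condensates}

\begin{Definition}[\cite{GJF}]
An object $Y$ of a possibly large $\V_n$-category is a \textit{condensate} of an object $X$, written $Y\preceq X$, if there are 1-morphisms $f:X\rightarrow Y$ and $g:Y\rightarrow X$ such that $Id_Y\preceq fg$ in $End(Y)$. When $n=0$, the last condition means $Id_Y=fg$.
\end{Definition}

\noindent This relation is preserved by all covariant and contravariant enriched functors. We write $\fX^{[1]}$ for the enriched category of arrows in $\fX$.

\begin{Proposition}\label{prop:absolute}
The following hold for every $n\geq 0$.
\begin{enumerate}
\item In the category of arrows of a $\V_n$-category, every condensate of an equivalence is an equivalence. Hence a natural transformation that is invertible at $X$ is invertible at every condensate of $X$.
\item In a $\V_n$-module, every condensate of an atomic object is atomic.
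\item The essential image of a fully faithful functor in $\V_{n+1}$ is closed under condensates.
\end{enumerate}
\end{Proposition}
\begin{proof}
We first show that 1 implies 2 and 3 for the same $n$. An object $Y$ is atomic when the comparison maps
$$\mathrm{colim}\, Hom(Y,M_i)\rightarrow Hom(Y,\mathrm{colim}\, M_i),\quad W\boxtimes Hom(Y,M)\rightarrow Hom(Y,W\boxtimes M)$$
are invertible. They are enriched natural in $Y$, whence 2. Let $\phi$ be fully faithful, with induced adjunction $\phi_!\dashv\phi^*$ on presheaves, and let $Y\preceq\phi X$. Then $\phi^*Y\preceq X$, so $\phi^*Y$ is represented by an object $X'$ by 2. The counit of the adjunction is invertible at $\phi X$, hence at $Y$. Thus $Y\simeq\phi X'$, whence 3.

For $n=0$, statement 1 says that retracts of isomorphisms are isomorphisms. Assume 1, 2 and 3 for $n$, and let us prove 1 for $n+1$. By the Yoneda lemma, it suffices to consider an arrow $\phi:\fY_0\rightarrow\fY_1$ of $\V_{n+1}$ that is a condensate of an equivalence $\psi:\fX_0\rightarrow\fX_1$. Write $(f_0,f_1):\psi\rightarrow\phi$ and $(g_0,g_1):\phi\rightarrow\psi$ for the two 1-morphisms.

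Let $\widetilde{\fY}=\fY_0\times_{\fY_1}\fY_1^{[1]}$ be the category of pairs $(a,\phi a\rightarrow y)$, and define $\widetilde{\fX}$ similarly. This construction is a weighted limit, hence an enriched functor of $\phi$, so $\widetilde{\fY}\preceq\widetilde{\fX}$. We thus have functors $f:\widetilde{\fX}\rightarrow\widetilde{\fY}$ and $g:\widetilde{\fY}\rightarrow\widetilde{\fX}$, and transformations $\sigma:Id\rightarrow fg$ and $\pi:fg\rightarrow Id$, such that the identity transformation is a condensate of $\pi\sigma$. For $Y$ in $\widetilde{\fY}$, consider the maps of presheaves
$$Hom(-,Y)\xrightarrow{\ g\ }Hom(g-,gY)\xrightarrow{\ t\,\mapsto\, \pi_Y\circ f(t)\circ\sigma\ }Hom(-,Y).$$
By the Yoneda lemma, their composite is postcomposition with $\pi_Y\sigma_Y$. Therefore
\begin{equation}\label{eq:hom}
Hom(-,Y)\preceq Hom(g-,gY)\quad\text{in the $\V_n$-category }\PP(\widetilde{\fY}).
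\end{equation}
For $a$ in $\fY_0$, put $\overline{a}=(a,Id_{\phi a})$, and let $\iota_a:(0,0\rightarrow\phi a)\rightarrow\overline{a}$ be the canonical morphism. The image of $\iota_a$ under $Hom(-,\overline{b})$ is the map $\phi:Hom(a,b)\rightarrow Hom(\phi a,\phi b)$. Moreover, $g\iota_a\simeq\iota_{g_0a}$ and $g\overline{b}\simeq\overline{g_0b}$. As $\psi$ is fully faithful, the presheaf $Hom(g-,g\overline{b})$ inverts $\iota_a$. By \eqref{eq:hom} and 1 for $n$, so does $Hom(-,\overline{b})$. Hence $\phi$ is fully faithful. Every $y$ in $\fY_1$ is a condensate of $f_1g_1y$, which lies in the essential image of $\phi$ because $\psi$ is essentially surjective. By 3 for $n$, the functor $\phi$ is an equivalence.
\end{proof}

\begin{Proposition}\label{prop:generation}
In a linear $(n+1)$-category, $\langle\mathcal{S}\rangle$ consists of the condensates of finite direct sums of objects of $\mathcal{S}$.
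\end{Proposition}
\begin{proof}
One inclusion is proposition \ref{prop:absolute}.3. Conversely, let $Y$ lie in $\langle\mathcal{S}\rangle$. As a presheaf on $\mathcal{S}$, it is the colimit of its bar resolution. Since $Y$ is atomic, $End(Y)$ is the colimit in $\V_n$ of a simplicial object with zeroth term $\coprod_{X\in\mathcal{S}}Hom(X,Y)\boxtimes Hom(Y,X)$, augmented by composition. If $n=0$, the augmentation is surjective, so $Id_Y$ is a finite sum of composites $f_ig_i$ through objects $X_i$ of $\mathcal{S}$. If $n\geq 1$, let $\mathfrak{E}\subseteq End(Y)$ be the subcategory generated by all such composites. The colimit cone factors through $\mathfrak{E}$, so $\mathfrak{E}=End(Y)$. By induction on $n$, we get $Id_Y\preceq\boxplus_i f_ig_i$ for finitely many of them. In both cases, $Y\preceq\boxplus_iX_i$.
\end{proof}

\subsection{Multifusion $n$-Categories}

For an object $X$ of a linear $n$-category with $n\geq 1$, let $\Omega^n_X$ denote the $\kk$-algebra of $n$-endomorphisms of the iterated identity of $X$. It is commutative if $n\geq 2$. We call $X$ \textit{simple} if $\Omega^n_X$ is a division algebra. The \textit{connected components} are the classes of simple objects under the equivalence relation generated by the existence of a non-zero 1-morphism. For $n=2$, the next definition is that of \cite{DR,D5}.

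\begin{Definition}
A linear 0-category is \textit{compact semisimple} if it is finite dimensional, and a linear 1-category is so if it is finite semisimple. For $n\geq 2$, a linear $n$-category is compact semisimple if its $Hom$'s are compact semisimple, its 1-morphisms have left and right adjoints, and it has finitely many connected components.

For $n\geq 1$, a \textit{multifusion $n$-category} is a rigid monoidal $n$-category that is compact semisimple. It is \textit{fusion} if its unit is simple.
\end{Definition}

\begin{Lemma}\label{lem:Schur}
Let $n\geq 2$, and let $\fX$ be a linear $n$-category whose $Hom$'s are compact semisimple and whose 1-morphisms have both adjoints.
\begin{enumerate}
\item Every object is a finite direct sum of simple objects.
\item If $Y$ is simple and $f:X\rightarrow Y$ is non-zero, then $Y\preceq X$.
\item $\fX$ is compact semisimple if and only if it has a generator. In that case $\fX\simeq\boxplus_i\Sigma End(X_i)$, for any simple representatives $X_i$ of its components.
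\end{enumerate}
\end{Lemma}
\begin{proof}
Statements 1 and 2 hold in finite semisimple 1-categories, and we argue by induction. For 1, write $Id_X=p_1\boxplus\dots\boxplus p_r$ with $p_i$ simple. The $p_i$ correspond to the primitive idempotents of $\Omega^n_X$. These are orthogonal, so $p_ip_j=0$ for $i\neq j$ by the Eckmann--Hilton argument. Hence each $Hom(W,X)$ is the direct sum of the full subcategories $H_i(W)$ of 1-morphisms killed by all $p_j$ with $j\neq i$. Let $X_i$ be the colimit of $X\xrightarrow{p_i}X\xrightarrow{p_i}\cdots$ in $\PP(\fX)$. Its value at $W$ is $H_i(W)$, so $X\simeq\boxplus_iX_i$. The $X_i$ are retracts of $X$, so they lie in $\fX$. They are non-zero and there are $r$ of them, so they are simple.

For 2, the counit $ff^R\rightarrow Id_Y$ is non-zero by the triangle identity, and $Id_Y$ is simple. By induction, $Id_Y\preceq ff^R$.

By 2 and the existence of adjoints, connected simple objects are condensates of one another. So for $X_i$ simple, $\langle X_i\rangle$ contains the component of $X_i$. If $X_i$ and $X_j$ are not connected, all $Hom$'s between $\langle X_i\rangle$ and $\langle X_j\rangle$ vanish by proposition \ref{prop:generation}. Together with 1, this gives the decomposition in 3, and the generator $\boxplus_iX_i$. Conversely, if $X$ is a generator, every simple object receives a non-zero 1-morphism from one of the finitely many simple summands of $X$.
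\end{proof}

\begin{Definition}
A monoidal $n$-category $\fC$ is \textit{separable} if $\Sigma\fC$ is dualizable in $\V_{n+1}$. A compact semisimple $n$-category is \textit{locally separable} if it is dualizable in $\V_n$.
\end{Definition}

\noindent By lemma \ref{lem:Schur}, local separability means that $End(X)$ is separable for every simple object $X$. Separability implies local separability by lemma \ref{lem:dualizable}. Proposition \ref{prop:criterion} below shows that these notions agree with those of \cite{DSPS,D10} for $n\leq 2$.

\section{Adjoints and the Drinfeld Center}

\subsection{Existence of Adjoints}\label{sub:adjoints}

The following lemma generalizes the classical fact that one triangle identity suffices to produce an adjoint when idempotents split.

\begin{Lemma}\label{lem:zigzag}
Let $\fC$ be a monoidal $n$-category, $n\geq 1$. Let $h,h'$ be objects, and let $\eta:I\rightarrow h'h$ and $\epsilon:hh'\rightarrow I$ be 1-morphisms. Put $\zeta=(\epsilon h)\circ(h\eta)$. If $Id_h\preceq\zeta$, then $h$ has a right adjoint.
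\end{Lemma}
\begin{proof}
The $\V_{n-1}$-module $\PP(\fC)$ is monoidal. For $e$ in $\PP(\fC)$, let $[e,-]$ be the right adjoint of $e\Box-$. The latter functor is linear for the right action of $\PP(\fC)$ on itself, so this is an adjunction of lax linear functors \cite[section 7.3.2]{HA}. A lax linear endofunctor $T$ determines, functorially in $T$, an arrow $\beta(T):T(I)\Box h\rightarrow T(h)$. This arrow is an equivalence if $T$ is linear. Consider the lax linear transformations
$$[h,-]\xrightarrow{\ \eta\ }h'h[h,-]\longrightarrow h'\Box-\longrightarrow[h,hh'\Box-]\xrightarrow{\ \epsilon\ }[h,-].$$
By the interchange law and a triangle identity, the composite is $[\zeta,-]$. So the endomorphism $\beta([\zeta,-])$ of $\beta([h,-])$ factors through $\beta(h'\Box-)$. The assignment $e\mapsto\beta([e,-])$ is an enriched functor $\PP(\fC)^{op}\rightarrow\PP(\fC)^{[1]}$, so the identity is a condensate of this endomorphism. Therefore $\beta([h,-])\preceq\beta(h'\Box-)$. By proposition \ref{prop:absolute}.1, the map $[h,I]\Box h\rightarrow[h,h]$ is an equivalence, which means that $[h,I]$ is right adjoint to $h$. Taking sources of arrows, we also find $[h,I]\preceq h'$, so $[h,I]$ lies in $\fC$.
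\end{proof}

\begin{Corollary}\label{cor:rigid}
A monoidal $n$-category generated by objects having both adjoints is rigid.
\end{Corollary}
\begin{proof}
Objects with a right adjoint are closed under direct sums. Suppose that $e$ has a right adjoint and $h\preceq e$, by way of $f:e\rightarrow h$ and $g:h\rightarrow e$. Put $h'=e^R$, and compose the unit of $e$ with $f$ and its counit with $g$. Then $\zeta\simeq fg$, so $h$ has a right adjoint by lemma \ref{lem:zigzag}. Left adjoints are treated in $\fC^{mop}$. We conclude by proposition \ref{prop:generation}.
\end{proof}

\begin{Theorem}\label{thm:dualizablesemisimple}
Over any field, every dualizable linear $n$-category is compact semisimple.
\end{Theorem}
\begin{proof}
The case $n=0$ is clear. Let $\fX$ be dualizable, with $n\geq 1$. It is an object of $\nV{(n+1)}$, which is generated by $\nV{n}$. So $\fX$ is a condensate of a finite direct sum $\fY$ of copies of $\nV{n}$, by way of functors $F:\fY\rightarrow\fX$ and $G:\fX\rightarrow\fY$. Every object $X$ is a condensate of $FG(X)$, so the image under $F$ of a generator of $\fY$ generates $\fX$. If $n=1$, then $\fX\simeq\Sigma A$ for an algebra $A$ that is finite dimensional and projective as a bimodule. Thus $A$ is separable, and $\fX$ is finite semisimple.

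Let $n\geq 2$. The $Hom$'s of $\fX$ are dualizable, hence compact semisimple by induction. By lemma \ref{lem:Schur}, it remains to produce adjoints. As $\fX^{op}$ is also dualizable, right adjoints suffice. A 1-morphism $X\rightarrow Y$ is the composite of an inclusion, an endomorphism of $X\boxplus Y$, and a projection. Inclusions and projections have adjoints, so we need only treat an endomorphism $h:X\rightarrow X$.

The 1-morphisms of $\fY$ have adjoints by lemma \ref{lem:dualizable}.3, so $e=FG(h)$ has a right adjoint $e^R$. The relation $\fX\preceq\fY$ provides transformations $\sigma:Id\rightarrow FG$ and $\pi:FG\rightarrow Id$, and modifications $\sigma':Id\rightarrow\pi\sigma$ and $\pi':\pi\sigma\rightarrow Id$, such that the identity is a condensate of $\pi'\sigma'$. We use the same letters for their components at $X$. Naturality gives $h\pi\simeq\pi e$ and $\sigma h\simeq e\sigma$. Set $h'=\pi e^R\sigma$ and
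$$\eta:Id\xrightarrow{\sigma'}\pi\sigma\longrightarrow\pi e^Re\sigma\simeq h'h,\qquad\epsilon:hh'\simeq\pi ee^R\sigma\longrightarrow\pi\sigma\xrightarrow{\pi'}Id.$$
By the triangle identity for $e$, the composite $\zeta=(\epsilon h)\circ(h\eta)$ is equivalent to
$$h\xrightarrow{h\sigma'}h\pi\sigma\simeq\pi e\sigma\simeq\pi\sigma h\xrightarrow{\pi'h}h.$$
Since $\sigma'$ is a modification, this is $(\pi'\sigma')h$. Hence $Id_h\preceq\zeta$, and lemma \ref{lem:zigzag} applies in $End(X)$.
\end{proof}

\begin{Corollary}\label{cor:nVect}
The symmetric monoidal $(n+1)$-category $\nV{(n+1)}$ is fully dualizable. That is, its objects have duals, and its $j$-morphisms have both adjoints for $1\leq j\leq n$.
\end{Corollary}
\begin{proof}
Its objects have duals by definition. It is the unit of $\V_{n+1}$, hence dualizable, hence compact semisimple.
\end{proof}

\begin{Lemma}\label{lem:moduleadjoint}
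Let $\fB$ be a rigid monoidal $n$-category, $n\geq 1$. If a $\fB$-module functor $F:\fM\rightarrow\fN$ has a left, respectively right, adjoint in $\V_n$, then it has one as a module functor.
\end{Lemma}
\begin{proof}
We treat left adjoints and left modules, the other cases being symmetric. The mate $F^L(B\Box N)\rightarrow B\Box F^L(N)$ is invertible for all objects $B$ and $N$. Indeed, on passing to right adjoints in $N$, it becomes the module constraint of $F$ at $B^R$. As the objects $B\boxtimes N$ generate, the mate is invertible on $\fB\boxtimes\fN$.

For any module $\fX$, the category $\Fun_{\fB}(\fX,\fM)$ is the totalization of $\Fun(\fB^{\boxtimes\bullet}\boxtimes\fX,\fM)$. Postcomposition with $F$ has a left adjoint in each degree. These left adjoints commute with all precomposition functors. By the previous paragraph, they also commute with the cofaces given by the action on $\fM$ and $\fN$. By corollary 4.7.4.18 of \cite{HA}, the functor $\Fun_{\fB}(\fX,\fM)\rightarrow\Fun_{\fB}(\fX,\fN)$ has a left adjoint computed degreewise, which thus commutes with precomposition in $\fX$. The 2-categorical Yoneda lemma concludes the proof.
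\end{proof}

\begin{Corollary}\label{cor:Sigma}
If $\fC$ is a locally separable multifusion $n$-category, then $\Sigma\fC$ is compact semisimple.
\end{Corollary}
\begin{proof}
The objects of $\Sigma\fC$ are the condensates of finite direct sums of copies of the module $\fC$. Dualizable objects of $\V_n$ are closed under sums and condensates by proposition \ref{prop:absolute}.2. So the $Hom$'s of $\Sigma\fC$ are dualizable, hence compact semisimple. In particular, the modules in $\Sigma\fC$ have dualizable underlying $n$-categories. Its 1-morphisms then have adjoints by lemmas \ref{lem:dualizable}.3 and \ref{lem:moduleadjoint}, and lemma \ref{lem:Schur}.3 applies.
\end{proof}

\subsection{The Drinfeld Center}

We fix $n\geq 1$ and a locally separable multifusion $n$-category $\fC$. Its \textit{Drinfeld center} $\ZZ(\fC)$ is the $n$-category of $\fC$-$\fC$-bimodule endofunctors of $\fC$. This is the endomorphism object of the unit in the monoidal category of bimodules, and so it is an $E_2$-algebra. Forgetting the two module structures one at a time gives a commutative square of monoidal $n$-categories
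\begin{equation}\label{eq:square}
\begin{tikzcd}
\ZZ(\fC) \arrow[r, "U"] \arrow[d, "V"'] & \fC^{mop} \arrow[d, "\rho"] \\
\fC \arrow[r, "\lambda"'] & \EEnd(\fC).
\end{tikzcd}
\end{equation}
Here $\fC^{mop}$ and $\fC$ are identified, by evaluation at $I$, with the left and the right module endofunctors of $\fC$. The functors $\lambda$ and $\rho$ are the left and right regular actions.

\begin{Lemma}\label{lem:center}
For $1\leq j<n$, every $j$-morphism of $\ZZ(\fC)$ has both adjoints. The functors $\Omega^{n-1}U$ and $\Omega^{n-1}V$ are faithful, and they induce the same inclusion $\Omega^n\ZZ(\fC)\subseteq\Omega^n\fC$.
\end{Lemma}
\begin{proof}
The bar resolution of the bimodule $\fC$ exhibits $\ZZ(\fC)$ as the totalization of $\Fun(\fC^{\boxtimes\bullet},\fC)$. Every term is dualizable, so it has adjoints at all levels by theorem \ref{thm:dualizablesemisimple}. The space of adjunctions extending a given 1-morphism of an $(\infty,2)$-category is empty or contractible \cite{RV}. So a 1-morphism in a limit has an adjoint as soon as all its projections do. The $Hom$'s of a limit are the limits of the $Hom$'s, which proves the first claim. As plain functors, $U$ and $V$ are both the projection to the zeroth term. The totalization of a cosimplicial object of $\V_0$ is a subspace of its zeroth term, which proves the second claim.
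\end{proof}

We say that a square such as \eqref{eq:square} is \textit{adjointable} if its horizontal functors have right adjoints and the mate $VU^R\rightarrow\lambda^R\rho$ is invertible. The base change formula announced in the introduction is the case $j=n-1$ of the next result.

\begin{Proposition}\label{prop:basechange}
The multiplication $m:\fC\boxtimes\fC\rightarrow\fC$ has a left adjoint $m^L$ as a bimodule functor. For $0\leq j\leq n-1$, the square obtained by applying $\Omega^j$ to \eqref{eq:square} is adjointable. Write $R_j=(\Omega^jU)^R(I)$, and let $\eta_j:I\rightarrow R_j$ be the unit. Then $R_0\simeq m\circ m^L$, and $R_{j+1}\simeq\eta_j^R\circ\eta_j$ for $j\leq n-2$.
\end{Proposition}
\begin{proof}
The functor $m$ has a left adjoint in $\V_n$ by lemma \ref{lem:dualizable}.3. The monoidal $n$-category $\fC\boxtimes\fC^{mop}$ is rigid by corollary \ref{cor:rigid}, so lemma \ref{lem:moduleadjoint} gives the first claim.

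As $\fC\boxtimes\fC$ is the free right module on $\fC$, the square \eqref{eq:square} is equivalent to
$$\begin{tikzcd}
\Fun_{\fC\text{-}\fC}(\fC,\fC) \arrow[r, "-\circ m"] \arrow[d] & \Fun_{\fC\text{-}\fC}(\fC\boxtimes\fC,\fC) \arrow[d] \\
\Fun_{\text{-}\fC}(\fC,\fC) \arrow[r, "-\circ m"'] & \Fun_{\text{-}\fC}(\fC\boxtimes\fC,\fC),
\end{tikzcd}$$
where the vertical functors forget the left module structure. The horizontal functors have right adjoint $-\circ m^L$, and forgetting the left module structure preserves the adjunction $m^L\dashv m$. So \eqref{eq:square} is adjointable, and $R_0\simeq m\circ m^L$.

Assume that the $j$-th square is adjointable, with $j\leq n-2$. Then $V(\eta_j)$ is identified with the unit $I\rightarrow(\Omega^j\lambda)^R(I)$. The two adjunctions thus identify the $(j+1)$-th square with
$$\begin{tikzcd}[column sep=large]
Hom_{\Omega^j\ZZ(\fC)}(I,I) \arrow[r, "\eta_j\circ-"] \arrow[d, "V"'] & Hom_{\Omega^j\ZZ(\fC)}(I,R_j) \arrow[d, "V"] \\
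Hom_{\Omega^j\fC}(I,I) \arrow[r, "V(\eta_j)\circ-"'] & Hom_{\Omega^j\fC}(I,VR_j).
\end{tikzcd}$$
By lemma \ref{lem:center}, $\eta_j$ has a right adjoint, and $V$ preserves this adjunction. Hence the square is adjointable, with right adjoints $\eta_j^R\circ-$ and $V(\eta_j^R)\circ-$. In particular, $R_{j+1}\simeq\eta_j^R\circ\eta_j$.
\end{proof}

We put $\mathcal{E}=\Omega^{n-1}\ZZ(\fC)$ and $R=R_{n-1}$. The right adjoint of a monoidal functor is lax monoidal, so $R$ is an algebra in the 1-category $\mathcal{E}$, with unit $\eta_{n-1}$.

\begin{Proposition}\label{prop:criterion}
The following are equivalent:
\begin{enumerate}
\item $\fC$ is separable.
\item $\ZZ(\fC)$ is compact semisimple.
\item $\mathcal{E}$ is finite semisimple.
\item The unit $I\rightarrow R$ has a retraction in $\mathcal{E}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
If $\Sigma\fC$ is dualizable, then so is $\EEnd(\Sigma\fC)$, and therefore so is $\ZZ(\fC)=\Omega\EEnd(\Sigma\fC)$. Thus 1 implies 2 by theorem \ref{thm:dualizablesemisimple}, and 2 implies 3 by definition. The unit $I\rightarrow R$ is a monomorphism because $\Omega^{n-1}U$ is faithful, so 3 implies 4.

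Assume 4, so that $I\preceq R_{n-1}$. If $I\preceq R_{j+1}\simeq\eta_j^R\circ\eta_j$ in $\Omega^{j+1}\ZZ(\fC)$, then $I\preceq R_j$ in $\Omega^j\ZZ(\fC)$ by the definition of a condensate. Hence $Id_{\fC}\preceq m\circ m^L$, that is, the bimodule $\fC$ is a condensate of the free bimodule $\fC\boxtimes\fC$. It is then atomic by proposition \ref{prop:absolute}.2, and 1 follows from lemma \ref{lem:dualizable}.1.
\end{proof}

\section{Separability and Full Dualizability}

\subsection{The Degree}

We first recall how to count the sheets of a commutative separable algebra. The argument is the splitting tower of \cite{Bal}.

\begin{Lemma}\label{lem:sheets}
Let $S$ be a commutative separable algebra in a symmetric fusion 1-category $\mathcal{A}$. There are a commutative algebra $T$ in $\mathcal{A}$ such that $Hom(I,T)$ is a field, and an integer $N\geq 0$, such that $T\otimes S\cong T^N$ as $T$-algebras. The integer $N=N(S)$ depends only on the object $S$, and it is positive if $S\neq 0$.
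\end{Lemma}
\begin{proof}
Consider the pairs $(T,N)$, where $T$ is a non-zero commutative algebra and $T\otimes S\cong T^N\times S'$ as $T$-algebras, for some $S'$. The pair $(I,0)$ is one. Comparing lengths, $N$ is at most the maximal length of $X\otimes S$ for $X$ simple. Choose a pair with $N$ maximal. The commutative $T$-algebra $S'$ is separable, so $S'\otimes_TS'\cong S'\times S''$ as $S'$-algebras. It follows that $S'\otimes S\cong(S')^{N+1}\times S''$, and maximality forces $S'=0$. Replace $T$ by its quotient by a maximal ideal. Then $Hom(I,T)=End_T(T)$ is a field by Schur's lemma.

The tensor product of two non-zero objects of $\mathcal{A}$ is non-zero, so $N>0$ if $S\neq 0$. If also $T'\otimes S\cong(T')^{N'}$ with $T'\neq 0$, then $(T\otimes T')^N\cong(T\otimes T')^{N'}$, whence $N=N'$.
\end{proof}

For the rest of this subsection, let $n\geq 2$, and let $\fC$ be a locally separable fusion $n$-category. We put
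$$\mathcal{F}=\Omega^{n-1}\fC,\qquad\mathcal{G}=\Omega^{n-1}\EEnd(\fC),\qquad S=(\Omega^{n-1}\lambda)^R(I)\in\mathcal{F}.$$
Applying $\Omega^{n-1}$ to \eqref{eq:square} gives a square of $E_n$-algebras, hence of braided monoidal 1-categories. So $R$ and $S$ are commutative algebras. Write $v=\Omega^{n-1}V:\mathcal{E}\rightarrow\mathcal{F}$. The mate of a square of monoidal functors is a monoidal transformation, so proposition \ref{prop:basechange} gives an isomorphism of algebras
\begin{equation}\label{eq:vRS}
v(R)\cong S.
\end{equation}
The 1-category $\mathcal{E}$ is rigid by lemma \ref{lem:center}. It is an $E_{n+1}$-algebra with $n+1\geq 3$, so its braiding is symmetric. Hence the direct summands of objects in the image of $v$ form a symmetric fusion subcategory $\mathcal{A}\subseteq\mathcal{F}$, and this subcategory contains $S$.

\begin{Lemma}\label{lem:Sseparable}
The algebra $S$ is separable.
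\end{Lemma}
\begin{proof}
We work in the compact semisimple 2-category $\Omega^{n-2}\fC$. Let $Y=(\Omega^{n-2}\lambda)^R(I)$, with unit $\eta:I\rightarrow Y$. The adjunction gives an equivalence of right $\mathcal{F}$-module 1-categories $\mathcal{G}\simeq Hom(I,Y)$, which sends the unit of $\mathcal{G}$ to $\eta$. The internal endomorphism algebras of these two objects are $S$ and the monad $\eta^R\eta$, so these algebras are isomorphic.

The counit $\epsilon:\eta\eta^R\rightarrow Id_Y$ is a morphism in the semisimple 1-category $End(Y)$. So there is $\gamma:Id_Y\rightarrow\eta\eta^R$ with $\epsilon\cdot\gamma\cdot\epsilon=\epsilon$. The whiskering $\epsilon\eta$ is a split epimorphism by the triangle identity, and therefore $(\epsilon\cdot\gamma)\eta=Id_{\eta}$. Thus the bimodule map $\eta^R\gamma\eta$ is a section of the multiplication $\eta^R\epsilon\eta$.
\end{proof}

Since $\fC$ is locally separable and fusion, $K=\Omega^n\fC$ is a finite separable field extension of $\kk$. The functors $\lambda$ and $\rho$ induce two homomorphisms, still denoted $\lambda$ and $\rho$, from $K$ to the commutative algebra $\Omega^n\EEnd(\fC)\cong Hom(I,S)$. Let $e\in K\otimes_{\kk}K$ be the separability idempotent, and let $S^0$ be the direct factor of $S$ cut out by $(\lambda\otimes\rho)(e)$. This is the largest factor on which the two actions of $K$ agree. Evaluation at $I$ gives a homomorphism $\Omega^n\EEnd(\fC)\rightarrow K$ that retracts both $\lambda$ and $\rho$. It sends $(\lambda\otimes\rho)(e)$ to $1$, so $S^0\neq 0$.

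\begin{Definition}
The \textit{degree} of $\fC$ is the positive integer $\deg(\fC)=N(S^0)$.
\end{Definition}

\noindent If $\kk$ is algebraically closed, then $S^0=S$, and $\deg(\fC)$ is the Frobenius--Perron dimension of $S$.

\begin{Theorem}\label{thm:degree}
Let $\kk$ be any field, and let $n\geq 2$. A locally separable fusion $n$-category $\fC$ is separable if and only if $\deg(\fC)\neq 0$ in $\kk$.
\end{Theorem}
\begin{proof}
By lemma \ref{lem:center}, $K_0=End_{\mathcal{E}}(I)$ is a subalgebra of $K$, hence a subfield. The adjunction defining $R$ gives an isomorphism of $K_0$-algebras $Hom_{\mathcal{E}}(I,R)\cong K$. Under \eqref{eq:vRS}, the functor $v$ sends $t\in K$ to $\rho(t)\in Hom(I,S)$. As $R$ is dualizable, its multiplication has a partial trace
$$tr_R:R\rightarrow R\otimes R\otimes R^*\rightarrow R\otimes R^*\cong R^*\otimes R\rightarrow I,$$
and $v(tr_R)=tr_S$. Define the $K_0$-linear map $\tau:K\rightarrow K_0$ by $\tau(t)=tr_R\circ t$. We claim that
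\begin{equation}\label{eq:trace}
\tau=\deg(\fC)\cdot\mathrm{Tr}_{K/K_0}.
\end{equation}

By lemmas \ref{lem:Sseparable} and \ref{lem:sheets}, there is a commutative algebra $T$ in $\mathcal{A}$ with $T\otimes S\cong T^N$ and $N\geq 1$, such that $L=Hom(I,T)$ is a field. Apply the symmetric monoidal functor $T\otimes-$ from $\mathcal{A}$ to $T$-modules. It induces an embedding $\iota:K\rightarrow L$ and a homomorphism $Hom(I,S)\rightarrow L^N$, and it turns $tr_S$ into the sum map $T^N\rightarrow T$. The homomorphism $\lambda$ becomes $(\iota,\dots,\iota)$, while $\rho$ becomes a tuple $(\sigma_1,\dots,\sigma_N)$ of $\kk$-embeddings $K\rightarrow L$. The element $(\iota\otimes\sigma_i)(e)$ is $1$ if $\sigma_i=\iota$, and is $0$ otherwise. Therefore
$$\iota\circ\tau=\sigma_1+\dots+\sigma_N\qquad\text{and}\qquad\deg(\fC)=\#\{i\mid\sigma_i=\iota\}.$$
On the other hand, $K/K_0$ is separable, so $\tau=\mathrm{Tr}_{K/K_0}(\alpha\cdot-)$ for some $\alpha\in K$. Thus $\iota\circ\tau=\sum_{\sigma}\sigma(\alpha)\sigma$, where $\sigma$ runs over the embeddings $K\rightarrow\overline{L}$ that agree with $\iota$ on $K_0$. Distinct embeddings are linearly independent. Comparing the coefficients of $\iota$ gives $\alpha=\deg(\fC)$, which proves \eqref{eq:trace}.

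Suppose that $\deg(\fC)\neq 0$ in $\kk$. By \eqref{eq:trace}, there is $t\in K$ with $\tau(t)=1$. Multiplication by $t$ followed by $tr_R$ is then a retraction of the unit of $R$, so $\fC$ is separable by proposition \ref{prop:criterion}.

Conversely, suppose that $\fC$ is separable. Then $\mathcal{E}$ is semisimple, and its unit is simple because $K_0$ is a field. The morphism $tr_R$ is non-zero, since its image $T^N\rightarrow T$ is non-zero. It therefore has a section $t:I\rightarrow R$. So $\tau\neq 0$, and $\deg(\fC)\neq 0$ in $\kk$ by \eqref{eq:trace}.
\end{proof}

\begin{Example}\label{ex:group}
Let $G$ be a finite group, and let $\fC=\boxplus_{g\in G}\nV{n}$ be the fusion $n$-category of $G$-graded objects, with $n\geq 2$. Then $\mathcal{F}=\mathbf{Vect}$ and $\mathcal{G}=\boxplus_{g\in G}\mathbf{Vect}$, and $\Omega^{n-1}\lambda$ is the diagonal functor. So $S=\kk^G$ and $\deg(\fC)=|G|$. If the characteristic of $\kk$ divides $|G|$, then $\fC$ is not separable, and $\Sigma\fC$ is compact semisimple but not dualizable. For $n=2$ and $G=\mathbb{Z}/p$, this example appears in \cite{D10}.
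\end{Example}

\begin{Example}
Suppose that $\fC$ has one connected component, so that $\fC\simeq\Sigma\Omega\fC$ and $\Omega\EEnd(\fC)\simeq\ZZ(\Omega\fC)$. Evaluation at $I$ gives a retraction $\mathcal{G}\rightarrow\mathcal{F}$ of $\Omega^{n-1}\lambda$, which is faithful by lemma \ref{lem:center} applied to $\Omega\fC$. So $\Omega^{n-1}\lambda$ is fully faithful, $S=I$, and $\deg(\fC)=1$. Connected locally separable fusion $n$-categories with $n\geq 2$ are thus separable over every field. For $n=2$, compare \cite{BJS}.
\end{Example}

\begin{Remark}
By corollary \ref{cor:Sigma} and lemma \ref{lem:Schur}.3, the separability of a locally separable multifusion $n$-category reduces to that of finitely many fusion $n$-categories. Theorems \ref{thm:dualizablesemisimple} and \ref{thm:degree} therefore characterize the dualizable linear $n$-categories over any field recursively, down to the separability of fusion 1-categories.
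\end{Remark}

\subsection{Full Dualizability}

\begin{Theorem}\label{thm:charzero}
Let $\kk$ have characteristic zero. Every compact semisimple $n$-category is dualizable, and every multifusion $n$-category is separable.
\end{Theorem}
\begin{proof}
We prove the first claim by induction. It is clear for $n=0$. It holds for $n=1$ because finite dimensional semisimple $\kk$-algebras are separable. Assume it for some $n\geq 1$, and let $\fX$ be a compact semisimple $(n+1)$-category. By lemma \ref{lem:Schur}.3, we have $\fX\simeq\boxplus_i\Sigma\fC_i$ for finitely many fusion $n$-categories $\fC_i$. They are locally separable by the induction hypothesis, and it suffices to show that they are separable.

If $n=1$, we use that the Drinfeld center of a fusion 1-category over a field of characteristic zero is finite semisimple. This is due to \cite{ENO} for algebraically closed fields, and is corollaries 2.5.9 and 2.6.8 of \cite{DSPS} in general. Proposition \ref{prop:criterion} then applies. If $n\geq 2$, the positive integers $\deg(\fC_i)$ are non-zero in $\kk$, and theorem \ref{thm:degree} applies. This completes the induction.

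Now let $\fC$ be any multifusion $n$-category. It is locally separable by the first claim, so $\Sigma\fC$ is compact semisimple by corollary \ref{cor:Sigma}. Using the first claim again, $\Sigma\fC$ is dualizable.
\end{proof}

Combining this with theorem \ref{thm:dualizablesemisimple} and corollary \ref{cor:nVect}, we obtain theorem \ref{main:B}.

\begin{Corollary}\label{cor:classification}
In characteristic zero, the compact semisimple, the dualizable, and the fully dualizable linear $n$-categories coincide. They are the objects of $\nV{(n+1)}$.
\end{Corollary}

We turn to Morita categories, over an arbitrary field and for $n\geq 1$. Let $\fC$ and $\fD$ be monoidal $n$-categories. By theorem 4.8.4.1 of \cite{HA}, module functors $\PP(\Sigma\fC)\rightarrow\PP(\Sigma\fD)$ are $\fC$-$\fD$-bimodules in $\V_n$, and composition is the relative tensor product. Here $\fM\boxtimes_{\fC}\fN$ is the colimit in $\V_n$ of the two-sided bar construction. So it is universal for $\fC$-balanced functors to arbitrary linear $n$-categories, as is the relative 2-Deligne tensor product of \cite{D10}. We define the symmetric monoidal \textit{Morita $(n+2)$-category} $\mathbf{MF}n\mathbf{C}^{sep}$ as follows. Its objects are the separable monoidal $n$-categories, and its enrichment and tensor product are those of the full subcategory of $\V_{n+1}$ on the objects $\Sigma\fC$. The first part of the next theorem justifies the name.

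We call a monoidal $n$-category \textit{Morita 2-dualizable} if it is 2-dualizable in the symmetric monoidal 2-category of all algebras in $\V_n$, bimodules, and equivalence classes of bimodule functors.

\begin{Theorem}\label{thm:Morita}
Let $\kk$ be any field, and let $n\geq 1$.
\begin{enumerate}
\item The 1-morphisms from $\fC$ to $\fD$ in $\mathbf{MF}n\mathbf{C}^{sep}$ form the $(n+1)$-category of locally separable compact semisimple $\fC$-$\fD$-bimodules. Composition is the relative tensor product, which therefore preserves such bimodules.
\item We have $\mathbf{MF}n\mathbf{C}^{sep}\simeq\nV{(n+2)}$, and this symmetric monoidal $(n+2)$-category is fully dualizable.
\item A monoidal $n$-category is Morita 2-dualizable if and only if it is separable, and it is then multifusion.
\end{enumerate}
In characteristic zero, the objects of $\mathbf{MF}n\mathbf{C}^{sep}$ are exactly the multifusion $n$-categories, and its 1-morphisms are exactly the compact semisimple bimodules.
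\end{Theorem}
\begin{proof}
The category $\Fun(\Sigma\fC,\Sigma\fD)$ is the full subcategory of those bimodules that are atomic as right $\fD$-modules. As $\Sigma\fD$ is dualizable, lemma \ref{lem:dualizable}.2 shows that these are the bimodules whose underlying $n$-category is dualizable. With theorem \ref{thm:dualizablesemisimple}, this proves 1.

Every dualizable linear $(n+1)$-category is compact semisimple, so it has a generator and is of the form $\Sigma\fC$. This gives the equivalence in 2, and corollary \ref{cor:nVect} gives full dualizability.

An algebra $\fC$ is 2-dualizable when its evaluation bimodule has both adjoints. This means that $\fC$ is dualizable in $\V_n$ and dualizable as a module over $\fC\boxtimes\fC^{mop}$ \cite[section 4.1]{L}. Dualizable modules are the atomic ones \cite[lemma 3.22]{RZ}, so by lemma \ref{lem:dualizable}.1 this is separability. In that case $\Sigma\fC$ is compact semisimple, and its endomorphism $n$-category $\fC$ is multifusion. This proves 3. The last assertion follows from theorem \ref{thm:charzero}.
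\end{proof}

\begin{Remark}
The 4-category of \cite{D10} is assembled from bimodules by the method of \cite{JFS}, whereas ours is cut out of $\V_3$. We do not use the former model, and we do not construct a comparison functor between the two.
\end{Remark}

\begin{Corollary}
Let $\fC$ be a multifusion $n$-category over a field of characteristic zero.
\begin{enumerate}
\item The Drinfeld center $\ZZ(\fC)$ is a multifusion $n$-category. So is $\EEnd_{\fC}(\fM)$, for every compact semisimple $\fC$-module $\fM$.
\item If the monoidal structure of $\fC$ extends to an $E_m$-structure, then $\Sigma^m\fC$ is a fully dualizable linear $(n+m)$-category.
\end{enumerate}
\end{Corollary}
\begin{proof}
The monoidal $n$-categories in 1 are endomorphism objects in the compact semisimple $(n+1)$-categories $\EEnd(\Sigma\fC)$ and $\Sigma\fC$. For 2, the case $m=1$ has been proved. If $m\geq 2$, then $\Sigma\fC$ is compact semisimple and $E_{m-1}$-monoidal. It is generated by its unit, so it is rigid by corollary \ref{cor:rigid}. We conclude by induction on $m$.
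\end{proof}

\subsection{Field Theoretic Interpretation}

The cobordism hypothesis \cite{BD,L}, which has not been used so far, turns the above results into statements about field theories. Granting it, every multifusion $n$-category over a field of characteristic zero is the value on the point of an essentially unique framed fully extended $(n+2)$-dimensional topological field theory with target $\nV{(n+2)}$. Every such theory arises in this way. In characteristic $p$ and for $n\geq 2$, a fusion $n$-category yields such a theory exactly when it is locally separable and $p$ does not divide its degree. For the graded categories of example \ref{ex:group}, this is the familiar requirement of finite gauge theory that the order of the gauge group be invertible. We have not addressed which additional structures make these theories oriented. For $n=2$, this is the subject of a conjecture in \cite{D10}.

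\end{document}
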